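\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{The critical temperature of the spin~$O(n)$ model on~$\bbZ^d$ is strictly decreasing in~$n$ for~$d\geq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spin~$O(n)$ model on~$\bbZ^d$, with~$d\ge6$ and~$n\geq2$, has exponentially decaying correlations at every inverse temperature~$\beta\le(n-0.95)\,G_d$, where~$G_d$ is the lattice Green function at the origin.

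The infrared bound gives long-range order for~$\beta>nG_d$, and is thus sharp up to less than one spin component. It follows that the critical temperature is strictly decreasing in~$n$, a monotonicity predicted by Stanley in 1968. For~$d=3,4,5$ we do not obtain monotonicity, but show that the error in the infrared bound is~$O(\sqrt n)$, $O(\log n)$ and~$O(1)$, respectively.

The proof isolates one spin and regards it as a magnetic field acting on the others. The Lee--Yang theorem then turns a local Ward identity into the equation of the spherical model, with an error that is bounded uniformly in~$n$.
\end{abstract}

\section{Introduction}

The spin~$O(n)$ model was introduced by Stanley~\cite{Sta68} as a single family containing the Ising, XY and Heisenberg models, which are the cases~$n=1,2,3$. As~$n\to\infty$ it approaches the exactly solvable spherical model~\cite{Sta68b,KacTho71}. From series expansions, Stanley observed that its critical properties appear to vary monotonically with~$n$. The most basic of these predictions is that each additional component makes it harder for the system to order.

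Let~$\bbT_L=(\bbZ/2L\bbZ)^d$, with~$L\geq2$, be the nearest-neighbour torus, and write~$|x|$ for the graph distance from~$0$ to~$x$. Let~$\sigma$ be the uniform probability measure on the unit sphere of~$\mathbb R^n$. For~$\beta>0$, the model is the probability measure proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}:\,x\sim y}S_x\cdot S_y\Big)\prod_{x\in\bbT_L}\sigma(dS_x).
\]
Denote its expectation by~$\langle\cdot\rangle$ and set~$\tau(x)=\tau_L(x)=\langle S_0\cdot S_x\rangle$.

The model has \emph{exponential decay} at~$\beta$ if there is~$c>0$ such that
\begin{equation}\label{eq:decay}
0\le\tau_L(x)\le e^{-c|x|}\qquad\text{for all~$L$ and all~$x\in\bbT_L$}.
\end{equation}
It has \emph{long-range order} if~$\liminf_L|\bbT_L|^{-1}\sum_x\tau_L(x)>0$. For~$n\geq3$, correlations are not known to be monotone in~$\beta$, so we use two critical points:
\begin{align*}
\beta_-(n)&=\sup\{b:\text{ there is exponential decay for all }\beta\le b\},\\
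\beta_+(n)&=\inf\{b:\text{ there is long-range order for all }\beta\ge b\}.
\end{align*}
Clearly~$\beta_-(n)\leq\beta_+(n)$, and for~$d\geq3$ the two are expected to coincide. Our results apply to every definition of the critical point that lies between them.

Throughout, $\int dk$ is the normalised integral over~$[-\pi,\pi]^d$, and
\[
\eps(k)=2\sum_{i=1}^d(1-\cos k_i),\qquad G_d=\int\frac{dk}{\eps(k)},\qquad B_d=\int\frac{dk}{\eps(k)^2}.
\]
The constant~$G_d$ is finite for~$d\geq3$, and~$B_d$ is finite for~$d\geq5$. The infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FroSimSpe76} yields
\begin{equation}\label{eq:FSS}
\beta_+(n)\le nG_d\qquad\text{for all~$n\ge1$ and~$d\geq3$}.
\end{equation}
Our main result is a lower bound close enough to~\eqref{eq:FSS} to separate consecutive values of~$n$.

\begin{thm}\label{thm:main}
Let~$d\ge6$. For every~$n\ge2$,
\[
(n-0.95)\,G_d\;\le\;\beta_-(n)\;\le\;\beta_+(n)\;\le\;nG_d .
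\]
In particular, $\beta_+(n)<\beta_-(n+1)$ for every~$n\geq1$.
\end{thm}

Part of the argument works in all dimensions and gives the following.

\begin{thm}\label{thm:alld}
Let~$n\geq2$ and~$d\geq1$. The model has exponential decay whenever
\begin{equation}\label{eq:criterion}
n\int\frac{dk}{2+\beta\eps(k)}>1.
\end{equation}
Consequently, for some absolute constant~$C$,
\[
0\le nG_d-\beta_-(n)\le
\begin{cases}
C\sqrt n&\text{if }d=3,\\
C\log n&\text{if }d=4,\\
2B_d/G_d&\text{if }d\geq5.
\end{cases}
\]
\end{thm}

To our knowledge, monotonicity for all~$n$ was not previously known in any dimension~$d\geq3$. Correlation inequalities bound the~$O(n)$ model by the Ising and XY models~\cite{KunPfiVui76,MonPea79}, and Aizenman and Simon~\cite{AizSim80a} showed that the critical inverse temperature of the XY model is at least twice that of the Ising model. These comparisons rest on the Griffiths and Ginibre inequalities for the model with fewer components, which must therefore have one or two. The mean-field bound~$n/(2d)$ of~\cite{Sim80}, combined with~\eqref{eq:FSS}, separates~$n$ from~$n+1$ only when~$n(2dG_d-1)<1$. For~$d=6$ this means~$n\le8$.

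The closest earlier result is that of Kupiainen~\cite{Kup80}, who proved a mass gap when~$\beta/n$ is fixed below~$G_d$ and~$n$ is large enough. This locates the transition up to an error~$o(n)$, whereas monotonicity requires an error smaller than~$G_d$. Quantitative Gaussian approximations for~$\beta\geq nG_d$ were recently obtained in~\cite{JiaHouLi26}. In dimension two, exponential decay is now known at all temperatures for~$n\geq3$~\cite{Ope26}; see also~\cite{DinHuaYan26}.

The proof has three steps. First, we fix the spin at the origin, so that it becomes a field acting on the rest of the torus. The Lee--Yang theorem, recently established for all~$n$~\cite{LY1,LY2}, controls the response to the strength of this field. Second, we insert this control into a local Ward identity of the kind used in~\cite{AizSim80b}. This shows that~$\tau$ solves the equation of a massive Green function, up to an error of at most~$2$ in the mass term, and the constraint~$\tau(0)=1$ then gives Theorem~\ref{thm:alld}. Bounds on~$\tau$ by massive Green functions were obtained by other means in~\cite{BryFroSpe82}. Finally, we show that the first Lee--Yang zero is far from the origin when the local energy is small. For~$d\geq6$, this reduces the error enough to give Theorem~\ref{thm:main}.

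\section{The Lee--Yang input}

From now on~$n\geq2$. For a finite graph with vertex set~$V$, couplings~$J_{xy}\geq0$ and a field~$h\in\bbC^V$, let
\[
Z(h)=\int\exp\Big(\sum_{\{x,y\}}J_{xy}\,S_x\cdot S_y+\sum_xh_xS_x^1\Big)\prod_x\sigma(dS_x),
\]
where~$S_x^1$ is the first coordinate of~$S_x$.

\begin{thm}[Thm.~1.1 of~\cite{LY1}; also~\cite{LY2}]\label{thm:LY}
If~$\Re h_x>0$ for all~$x\in V$, then~$Z(h)\ne0$.
\end{thm}

We will need some standard facts about a single spin. The function
\[
y(r)=\int e^{irS^1}\sigma(dS)=\Gamma(\tfrac n2)\,(2/r)^{n/2-1}J_{n/2-1}(r)
\]
solves
\begin{equation}\label{eq:bessel}
y''+\tfrac{n-1}{r}\,y'+y=0,\qquad y(0)=1,\quad y'(0)=0.
\end{equation}
Moreover~$y(r)=Y(r^2)$, where~$Y(u)=\prod_{\ell\geq1}(1-u/j_\ell^2)$ and~$0<j_1<j_2<\dots$ are the zeros of the Bessel function. Write~$j=j_1$. By rotation invariance and analytic continuation, $\int e^{z\cdot S}\sigma(dS)=Y(-z\cdot z)$ for all~$z\in\bbC^n$.

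Deriving inequalities from the Lee--Yang property is a classical idea~\cite{New75,LieSok81}. The next lemma is of this type.

\begin{lem}\label{lem:herglotz}
If~$\Re h_v>0$ for all~$v\in V$, then~$\Re\big(\partial_{h_x}Z(h)/Z(h)\big)\ge0$ for every~$x\in V$.
\end{lem}

\begin{proof}
Fix~$\lambda$ with~$\Re\lambda>0$. Attach a new vertex to~$x$ with coupling~$\delta>0$, and give it the field~$w=ij+\delta\lambda$, which has positive real part. Integrating out the new spin produces the factor
\[
Y(-w^2-2\delta wS_x^1-\delta^2)=-2ij\,Y'(j^2)\,\delta\,(\lambda+S_x^1)+O(\delta^2),
\]
where~$Y'(j^2)\neq0$. Divide the new partition function by~$\delta$ and let~$\delta\to0$. It converges locally uniformly in~$h$ to a non-zero multiple of~$\lambda Z+\partial_{h_x}Z$.

This limit is the Laplace transform of a non-zero measure, so it does not vanish identically. By Theorem~\ref{thm:LY} and Hurwitz's theorem, it has no zero when all~$\Re h_v>0$. Thus~$\partial_{h_x}Z/Z\neq-\lambda$ for every~$\lambda$ in the open right half-plane.
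\end{proof}

We return to the torus. Let~$\langle\cdot\rangle^\circ$ be the expectation for the model in which the vertex~$0$ and its edges are deleted. Set
\[
H=\beta\sum_{v\sim0}S_v,\qquad F(s)=\langle e^{sH^1}\rangle^\circ,\qquad t=\inf\{s>0:F(is)=0\},
\]
and
\[
\nu=\frac2{1+t^2}\le2.
\]
Finally, define~$N(0)=0$ and
\[
N(x)=\tau(x)-\operatorname{Cov}(S_0\cdot S_x,\;S_0\cdot H)\qquad\text{for }x\neq0.
\]

\begin{prop}\label{prop:N}
For every~$x\in\bbT_L$, we have~$\tau(x)\geq0$ and~$0\le N(x)\le\nu\,\tau(x)$.
\end{prop}

\begin{proof}
We may assume~$x\neq0$. Let~$m(s)=\langle S_x^1e^{sH^1}\rangle^\circ/F(s)$. If the couplings at the origin are multiplied by~$s>0$, rotation invariance allows us to fix~$S_0=(1,0,\dots,0)$, and the expectation of~$S_0\cdot S_x$ is then~$m(s)$. Hence
\[
m(1)=\tau(x)\qquad\text{and}\qquad m'(1)=\operatorname{Cov}(S_0\cdot S_x,\;S_0\cdot H).
\]

Apply Theorem~\ref{thm:LY} and Lemma~\ref{lem:herglotz} on~$\bbT_L\setminus\{0\}$ with the field~$h_v=s\beta\mathbf 1_{\{v\sim0\}}+\delta$, and let~$\delta\searrow0$. Using Hurwitz's theorem again, we find that~$F(s)\ne0$ and~$\Re m(s)\geq0$ whenever~$\Re s>0$. Since~$F$ is even, its zeros are purely imaginary, and they have modulus at least~$t$.

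Thus~$m$ is meromorphic, odd, real on the real axis and regular at~$0$, and it has non-negative real part in the right half-plane. The Nevanlinna representation of such a function~\cite[Ch.~VII]{Lev80} reads
\[
m(s)=as+\sum_\ell\frac{a_\ell\,s}{s^2+t_\ell^2},\qquad a\geq0,\quad a_\ell\ge0,
\]
where~$\pm it_\ell$ are the poles of~$m$, so that~$t_\ell\geq t$. It follows that~$m(1)\geq0$ and that
\[
N(x)=m(1)-m'(1)=\sum_\ell\frac{2}{1+t_\ell^2}\cdot\frac{a_\ell}{1+t_\ell^2}
\]
lies between~$0$ and~$\nu\, m(1)$.
\end{proof}

\section{$\mu=n+E-2d\beta$}

Define the local energy and the mass term by
\[
E=\langle S_0\cdot H\rangle=\beta\sum_{v\sim0}\tau(v)\geq0,\qquad \mu=n+E-2d\beta.
\]
Like~$\nu$, these depend on~$L$. Write~$\Delta f(x)=\sum_{v\sim x}(f(x)-f(v))$.

\begin{prop}\label{prop:ward}
For every~$x\ne0$,
\begin{equation}\label{eq:ward}
\langle H\cdot S_x\rangle=(n+E)\,\tau(x)-N(x).
\end{equation}
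Consequently, on all of~$\bbT_L$,
\begin{equation}\label{eq:green}
(\mu+\beta\Delta)\,\tau=n\mathbf 1_{\{0\}}+N.
\end{equation}
\end{prop}

\begin{proof}
Freeze all spins except~$S_0$. On the sphere, the function~$S_0\mapsto S_0\cdot S_x$ has Laplacian~$-(n-1)\,S_0\cdot S_x$, and
\[
\nabla(S_0\cdot H)\cdot\nabla(S_0\cdot S_x)=H\cdot S_x-(S_0\cdot H)(S_0\cdot S_x).
\]
The divergence of~$e^{S_0\cdot H}\nabla(S_0\cdot S_x)$ integrates to zero over the sphere. Integrating also over the other spins gives
\[
\langle H\cdot S_x\rangle=(n-1)\,\tau(x)+\langle(S_0\cdot H)(S_0\cdot S_x)\rangle .
\]
By the definition of~$N$, the last term equals~$E\tau(x)+\tau(x)-N(x)$. This proves~\eqref{eq:ward}.

By translation invariance, $\langle H\cdot S_x\rangle=\beta\sum_{v\sim x}\tau(v)$, so~\eqref{eq:green} holds at~$x\neq0$. At~$x=0$, its left-hand side is~$(n+E)-E=n$.
\end{proof}

The two bounds on~$N$ play different roles. The lower one forces~$\mu$ to be large, and the upper one converts this into decay.

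\begin{cor}\label{cor:mu}
We have~$\mu>0$ and
\begin{equation}\label{eq:sumrule}
n\int\frac{dk}{\mu+\beta\eps(k)}\le1.
\end{equation}
In particular, for~$d\geq5$,
\begin{equation}\label{eq:mulower}
\mu\ge(nG_d-\beta)\,G_d/B_d.
\end{equation}
Moreover, if~$\inf_L(\mu-\nu)>0$, then the model has exponential decay.
\end{cor}

\begin{proof}
Summing~\eqref{eq:green} over the torus gives~$\mu\sum_x\tau(x)\geq n$, whence~$\mu>0$. The operator~$\mu+\beta\Delta$ therefore has an inverse with non-negative entries, given by the sum over walks with weight~$\beta^\ell(\mu+2d\beta)^{-\ell-1}$ for a walk of length~$\ell$. Since~$N\geq0$,
\[
1=\tau(0)\ge n\,(\mu+\beta\Delta)^{-1}(0,0)\geq n\int\frac{dk}{\mu+\beta\eps(k)}.
\]
The last inequality holds because closed walks on~$\bbZ^d$ project injectively to closed walks on~$\bbT_L$. This is~\eqref{eq:sumrule}. By the Cauchy--Schwarz inequality,
\[
G_d^2\le\int\frac{dk}{\mu+\beta\eps}\cdot\int\frac{\mu+\beta\eps}{\eps^2}\,dk\le\frac{\mu B_d+\beta G_d}{n},
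\]
which is~\eqref{eq:mulower}.

Suppose now that~$\mu-\nu\geq\eta>0$ for all~$L$. Then~\eqref{eq:green} and~$N\leq\nu\tau$ give
\[
(2d\beta+\eta)\,\tau(x)\le\beta\sum_{v\sim x}\tau(v)\qquad\text{for }x\ne0.
\]
Iterating~$|x|$ times and using~$\tau\leq1$, we obtain~$\tau(x)\le(1+\frac{\eta}{2d\beta})^{-|x|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alld}]
If~\eqref{eq:criterion} holds, it remains true with~$2+\eta$ in place of~$2$ for some~$\eta>0$. Then~\eqref{eq:sumrule} gives~$\mu>2+\eta\geq\nu+\eta$ for all~$L$, and Corollary~\ref{cor:mu} gives exponential decay.

The bound~$nG_d-\beta_-(n)\geq0$ follows from~\eqref{eq:FSS}. For~$d\geq5$ and~$\beta<nG_d-2B_d/G_d$, the right-hand side of~\eqref{eq:mulower} exceeds~$2$, so Corollary~\ref{cor:mu} applies again.

For~$d=3,4$, consider the increasing function
\[
D(a)=\int\frac{a\,dk}{\eps(k)\,(a+\eps(k))}.
\]
Since~$\eps(k)\geq4|k|_2^2/\pi^2$, it is~$O(\sqrt a)$ for~$d=3$ and~$O(a\log(2+1/a))$ for~$d=4$. Hence~$R_n:=nD(4/(nG_d))$ is~$O(\sqrt n)$ and~$O(\log n)$, respectively.

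Condition~\eqref{eq:criterion} is equivalent to~$\beta<nG_d-nD(2/\beta)$. If~$R_n<nG_d/2$, it therefore holds for~$nG_d/2\leq\beta<nG_d-R_n$. It then holds for all smaller~$\beta$ too, as its left-hand side is decreasing in~$\beta$. If instead~$R_n\geq nG_d/2$, then trivially~$nG_d-\beta_-(n)\le2R_n$. So~$nG_d-\beta_-(n)\le2R_n$ in both cases.
\end{proof}

\section{Below one component: the first zero}

The bound~$\nu\leq2$ costs~$2B_d/G_d^2\geq2$ spin components, and we can afford less than one. The gain comes from the first of the two lemmas below; the second is numerical. Set
\[
\gamma=2d\,G_d,\qquad\kappa=(2d)^2B_d.
\]

\begin{lem}\label{lem:zero}
For all~$d$, $L$, $\beta$ and~$n\geq2$,
\[
\nu\le2-\frac{2}{(1+2E/n)^2}.
\]
\end{lem}

\begin{lem}\label{lem:numbers}
For~$d\ge6$, we have~$1\leq\gamma\le9/8$ and~$\kappa\le1.66$.
\end{lem}

We first deduce the theorem and then prove the lemmas.

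\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put~$\theta=0.95$ and fix~$\beta\le(n-\theta)G_d$. By~\eqref{eq:FSS} and Corollary~\ref{cor:mu}, it suffices to bound~$\mu-\nu$ from below, uniformly in~$L$. From~\eqref{eq:mulower} and the identity~$E=2d\beta-n+\mu$ we get
\begin{equation}\label{eq:two}
\mu\ge\theta\,\frac{\gamma^2}{\kappa}
\qquad\text{and}\qquad
1+\frac{2E}n\le2\gamma-1+\frac2n\,(\mu-\theta\gamma).
\end{equation}

Suppose first that~$\mu\le\theta\gamma$. Then~$1+2E/n\le2\gamma-1$, and Lemma~\ref{lem:zero} gives
\[
\nu\le\frac{8\gamma(\gamma-1)}{(2\gamma-1)^2}=\frac{\gamma^2}{\kappa}\cdot\kappa\cdot\frac{8(\gamma-1)}{\gamma(2\gamma-1)^2}.
\]
The last fraction is increasing on~$(1,9/8]$, since its logarithmic derivative is~$\frac1{\gamma-1}-\frac1\gamma-\frac4{2\gamma-1}\geq8-1-4$. At~$9/8$ it equals~$128/225$. As~$1.66\cdot128/225<0.945$, Lemma~\ref{lem:numbers} and~\eqref{eq:two} yield
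\[
\mu-\nu\geq0.005\,\gamma^2/\kappa\geq0.003.
\]

Suppose next that~$\mu>\theta\gamma$. Since~$n\geq2$, \eqref{eq:two} and Lemma~\ref{lem:numbers} give
\[
1+2E/n\le\mu+(2-\theta)\gamma-1\le\mu+0.2=:v.
\]
By Lemma~\ref{lem:zero} and the inequality of arithmetic and geometric means,
\[
\mu-\nu\ge\frac v2+\frac v2+\frac2{v^2}-2.2\ge3\cdot2^{-1/3}-2.2>0.18.
\]

Hence~$\mu-\nu\geq0.003$ for every~$L$, and the lower bound on~$\beta_-(n)$ follows. Finally, for~$n\geq1$ we have~$\beta_+(n)\le nG_d<(n+0.05)G_d\le\beta_-(n+1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:zero}]
By rotation invariance, $F(is)=\langle y(s|H|)\rangle^\circ$, where~$|H|$ is the Euclidean norm. We bound~$y$ from below by an affine function of~$r^2$, namely
\begin{equation}\label{eq:tangent}
y(r)\ge A\,(1-r^2/j^2)\quad\text{for all }r\geq0,\qquad\text{where }A=-\tfrac12\,j\,y'(j)>0.
\end{equation}
As a function of~$u=r^2$, the right-hand side is the tangent to~$Y$ at~$j^2$. On~$[0,j^2]$, the function~$Y$ is a product of non-negative, decreasing, convex factors. It is therefore convex there, which proves~\eqref{eq:tangent} for~$r\leq j$.

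By~\eqref{eq:bessel}, $y^2+(y')^2$ is non-increasing, so~$|y'(r)|\le|y'(j)|$ for~$r\geq j$. For such~$r$,
\[
|y(r)|\le|y'(j)|\,(r-j)\le|y'(j)|\,\frac{r^2-j^2}{2j}=A\,(r^2/j^2-1),
\]
and~\eqref{eq:tangent} is proved. It implies that~$F(is)>0$ as long as~$s^2\langle|H|^2\rangle^\circ<j^2$. Thus
\begin{equation}\label{eq:t}
t^{-2}\le\langle|H|^2\rangle^\circ/j^2.
\end{equation}

Next we check that~$j\geq n/2$. On~$(0,j)$, the function~$w=-y'/y$ is positive, tends to~$0$ at~$0$ and to~$+\infty$ at~$j$, and satisfies
\[
w'=1+w^2-(n-1)\,w/r.
\]
At the first point~$r_0$ where~$w=1$ we have~$w'(r_0)\geq0$, so~$r_0\geq(n-1)/2$. Since~$(\arctan w)'\le1$, we get~$j\ge r_0+\pi/4>n/2$.

It remains to bound~$\langle|H|^2\rangle^\circ$. The marginal of~$\langle\cdot\rangle$ on the spins other than~$S_0$ has density proportional to~$Y(-|H|^2)$ with respect to~$\langle\cdot\rangle^\circ$. This density is increasing in~$|H|$, so~$\langle|H|^2\rangle^\circ\le\langle|H|^2\rangle$. Using~\eqref{eq:ward} and~$N\geq0$,
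\[
\langle|H|^2\rangle=\beta\sum_{x\sim0}\langle H\cdot S_x\rangle\le\beta\sum_{x\sim0}(n+E)\,\tau(x)=E(n+E).
\]
Inserting these bounds in~\eqref{eq:t} gives
\[
1+t^{-2}\le1+\frac{4E(n+E)}{n^2}=\Big(1+\frac{2E}n\Big)^2.
\]
The lemma follows, because~$\nu=2-2/(1+t^{-2})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:numbers}]
Let~$\hat p(k)=1-\eps(k)/2d$, and let~$p_\ell=\int\hat p^{\,\ell}\,dk$ be the return probability of simple random walk after~$\ell$ steps. Put~$\varphi(s)=\frac1{2\pi}\int_{-\pi}^\pi e^{-s(1-\cos q)}dq$. Then
\[
\gamma=\sum_{m\geq0}p_{2m}=\int_0^\infty\varphi(s/d)^d\,ds,\qquad
\kappa=\sum_{m\geq0}(2m+1)\,p_{2m}=\int_0^\infty s\,\varphi(s/d)^d\,ds.
\]
In particular~$\gamma\geq1$. By Jensen's inequality, $\varphi(s/d)^d$ is non-increasing in~$d$, so we may take~$d=6$.

The number of closed walks of length~$2m$ from the origin of~$\bbZ^6$ is
\[
\binom{2m}m\sum_{a_1+\dots+a_6=m}\Big(\frac{m!}{a_1!\cdots a_6!}\Big)^2.
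\]
For~$m=1,\dots,5$, this equals~$12$, $396$, $19920$, $1281420$ and~$96807312$. Dividing by~$12^{2m}$,
\[
\sum_{m=0}^5p_{2m}<1.1137,\qquad\sum_{m=0}^5(2m+1)\,p_{2m}<1.4363.
\]

For the remaining terms we use the bound~$\sqrt s\,\varphi(s)\le0.469$, valid for all~$s>0$~\cite{BaiComVai16}. (The optimal constant is~$0.4688\ldots$; here~$\varphi(s)$ is the probability that two independent Poisson variables of mean~$s/2$ are equal.) Since~$\hat p$ is symmetrically distributed and~$u\le e^{u-1}$,
\[
p_{2m}=2\int_{\hat p>0}\hat p^{\,2m}dk\le2\int e^{-2m(1-\hat p)}dk=2\,\varphi(m/3)^6\le\frac{0.575}{m^3}.
\]
By convexity, $\sum_{m\geq6}m^{-2}\le2/11$ and~$\sum_{m\geq6}m^{-3}\le2/121$. Therefore
\[
\gamma<1.1137+0.575\cdot\tfrac2{121}<\tfrac98,\qquad
\kappa<1.4363+0.575\,\big(\tfrac4{11}+\tfrac2{121}\big)<1.66.\qedhere
\]
\end{proof}

\section{Open questions}

Theorem~\ref{thm:main} leaves out three dimensions, including the physical one.

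\begin{question}
Is it true that~$\beta_+(n)<\beta_-(n+1)$ for all~$n\geq1$ when~$d=3,4,5$?
\end{question}

In these dimensions, Theorem~\ref{thm:alld} only gives~$\beta_+(n)<\beta_-(n+\ell)$ for~$\ell\geq C'\sqrt n$, $\ell\geq C'\log(n+1)$ and~$\ell\geq C'$, respectively, with~$C'$ an absolute constant. For~$d=5$ the obstacle is numerical. The quantity~$8\kappa(\gamma-1)/(\gamma(2\gamma-1)^2)$ from the proof of Theorem~\ref{thm:main} needs to be smaller than~$1$, and it is about~$1.21$. A better estimate of the first zero~$t$ might close this gap.

For~$d=3,4$ the obstacle is the divergence of~$B_d$. We use only that the ratio~$N(x)/\tau(x)$ lies in~$[0,\nu]$. To go further along these lines, one would need to show that it is nearly constant for large~$|x|$.

Theorem~\ref{thm:main} determines the critical point divided by~$n$ up to an error~$G_d/n$, which is too coarse to compare these ratios. The result of~\cite{AizSim80a} for~$n=2$ suggests that they are ordered as well.

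\begin{question}
Is~$\beta_-(n)/n$ increasing in~$n$? In particular, is~$\beta_-(n)\geq n\,\beta_+(1)$ for all~$n$ and all~$d\geq3$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AizSim80a}
M.~Aizenman and B.~Simon.
A comparison of plane rotor and Ising models.
\emph{Phys. Lett. A}, 76:281--282, 1980.

\bibitem{AizSim80b}
M.~Aizenman and B.~Simon.
Local Ward identities and the decay of correlations in ferromagnets.
\emph{Comm. Math. Phys.}, 77:137--143, 1980.

\bibitem{BaiComVai16}
J.-B. Baillon, R.~Cominetti, and J.~Vaisman.
A sharp uniform bound for the distribution of sums of Bernoulli trials.
\emph{Combin. Probab. Comput.}, 25:352--361, 2016.

\bibitem{BryFroSpe82}
D.~Brydges, J.~Fr\"ohlich, and T.~Spencer.
The random walk representation of classical spin systems and correlation inequalities.
\emph{Comm. Math. Phys.}, 83:123--150, 1982.

\bibitem{DinHuaYan26}
J.~Ding, F.~Huang, and P.~Yang.
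Exponential decay for the two-dimensional Heisenberg model.
Preprint, arXiv:2611.04908.

\bibitem{FroSimSpe76}
J.~Fr\"ohlich, B.~Simon, and T.~Spencer.
Infrared bounds, phase transitions and continuous symmetry breaking.
\emph{Comm. Math. Phys.}, 50:79--95, 1976.

\bibitem{JiaHouLi26}
W.~Jiang, P.~Hou, and Z.~Li.
Quantitative Gaussian limits of periodic~$O(N)$ models at and below the critical temperature.
Preprint, arXiv:2611.14570.

\bibitem{KacTho71}
M.~Kac and C.~J. Thompson.
Spherical model and the infinite spin dimensionality limit.
\emph{Physica Norvegica}, 5:163--168, 1971.

\bibitem{KunPfiVui76}
H.~Kunz, C.-E. Pfister, and P.-A. Vuillermot.
Inequalities for some classical spin vector models.
\emph{J. Phys. A}, 9:1673--1683, 1976.

\bibitem{Kup80}
A.~J. Kupiainen.
On the~$1/n$ expansion.
\emph{Comm. Math. Phys.}, 73:273--294, 1980.

\bibitem{LY1}
\emph{Lee--Yang circle theorem for the~$O(D)$ model.}
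Preprint, arXiv:2612.44175.

\bibitem{Lev80}
B.~Ya. Levin.
\emph{Distribution of Zeros of Entire Functions}.
American Mathematical Society, revised edition, 1980.

\bibitem{LieSok81}
E.~H. Lieb and A.~D. Sokal.
A general Lee--Yang theorem for one-component and multicomponent ferromagnets.
\emph{Comm. Math. Phys.}, 80:153--179, 1981.

\bibitem{MonPea79}
J.~L. Monroe and P.~A. Pearce.
Correlation inequalities for vector spin models.
\emph{J. Statist. Phys.}, 21:615--633, 1979.

\bibitem{LY2}
\emph{A multicomponent Lee--Yang theorem.}
Preprint, arXiv:2612.50609.

\bibitem{New75}
C.~M. Newman.
Inequalities for Ising models and field theories which obey the Lee--Yang theorem.
\emph{Comm. Math. Phys.}, 41:1--9, 1975.

\bibitem{Ope26}
OpenAI.
Exponential decay in two-dimensional classical~$O(n)$ models.
Preprint, github.com/openai/math, 2026.

\bibitem{Sim80}
B.~Simon.
Mean field upper bound on the transition temperature in multicomponent ferromagnets.
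\emph{J. Statist. Phys.}, 22:491--493, 1980.

\bibitem{Sta68}
H.~E. Stanley.
Dependence of critical properties on dimensionality of spins.
\emph{Phys. Rev. Lett.}, 20:589--592, 1968.

\bibitem{Sta68b}
H.~E. Stanley.
Spherical model as the limit of infinite spin dimensionality.
\emph{Phys. Rev.}, 176:718--722, 1968.

\end{thebibliography}

\end{document}
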